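\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title[Class numbers modulo $3$ and modulo squares]{Class Numbers of Quadratic Function Fields Modulo $3$ and Modulo Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

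\begin{abstract}
Theorems of Cohen--Lenstra type tell how often a class number is divisible by an odd prime. We study the non-zero residue classes, for quadratic extensions of $\F_q(t)$ with $q$ fixed and the genus tending to infinity. For every $q\equiv 1 \pmod 6$ other than $7$, we prove that the class number is $1$ modulo $3$ with lower density at least $1/4$, and likewise $2$ modulo $3$. The upper and lower densities of both classes tend to the conjectured value $0.3195\ldots$ as $q$ grows. More generally, we obtain the conjectured distribution of square classes modulo any odd squarefree divisor of $q-1$, with the same order of limits, and analogous results for central $L$-values and even $K$-groups. The proofs rest on the cohomology of braid groups with coefficients in Weil representations.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{EVW}, Ellenberg, Venkatesh and Westerland prove a form of the Cohen--Lenstra conjecture for quadratic function fields of large genus. Their theorem and its successors describe the $\ell$-Sylow subgroup of the class group. They therefore determine how often the class number is $0$ modulo $\ell$, but they do not distinguish between the other residue classes. In this article we separate the quadratic residues from the non-residues, when the constant field contains the $\ell$-th roots of unity. For $\ell=3$ this accounts for every residue class.

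Let $q$ be an odd prime power and, for $n\geq 3$, let $\mc H_n$ be the set of monic squarefree polynomials of degree $n$ in $\F_q[t]$. We write $\Prob_n$ and $\E_n$ for proportions and averages over $\mc H_n$. For $D\in\mc H_n$, the smooth projective curve $C_D$ with affine equation $y^2=D(t)$ has genus $g=\lfloor (n-1)/2\rfloor$. Let $P_D(u)\in\Z[u]$ be the numerator of its zeta function. Its class number is
$$h_D=|\mathrm{Pic}^0(C_D)|=P_D(1).$$

Friedman and Washington \cite{FW} proposed that, for fixed $q$ and large $g$, Frobenius acts on the Tate module of the Jacobian like a random matrix. If one takes the Weil pairing into account, as in \cite{Ach}, their heuristic makes the following prediction about $h_D$.

\begin{conjecture}\label{conj}
Fix $q$ and an odd integer $m$ prime to $q$. For every $a\in\Z/m$,
$$\Prob_n(h_D\equiv a \bmod m)-\Prob(\det(1-\gamma)=a)\longrightarrow 0\qquad (n\to\infty),$$
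where $\gamma$ is uniformly distributed among the elements of $\mathrm{GSp}_{2g}(\Z/m)$ of multiplier $q$.
\end{conjecture}

If instead $n$ is fixed and $q\to\infty$, the corresponding statement follows from the Chebotarev density theorem (see \cite{Ach,CFHS}). When the genus tends to infinity first, the two basic results are the following.

\begin{theorem}[Datskovsky--Wright, Bhargava--Shankar--Wang]\label{DW}
For every odd $q$,
$$\lim_{n\to\infty}\E_n\,|\mathrm{Pic}^0(C_D)[3]|=2.$$
\end{theorem}

\begin{theorem}[Ellenberg--Venkatesh--Westerland]\label{EVWthm}
Let $\ell$ be an odd prime and $A$ a finite abelian $\ell$-group. Consider the upper and lower densities of those imaginary quadratic extensions of $\F_q(t)$ whose class group has $\ell$-Sylow subgroup $A$. As $q\to\infty$ with $q\not\equiv 0,1\pmod\ell$, both tend to $|\mathrm{Aut}(A)|^{-1}\prod_{i\geq1}(1-\ell^{-i})$.
\end{theorem}

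\begin{remark}
\begin{enumerate}
\item[]
\item Theorem \ref{DW} goes back to \cite{DW}. As stated, it is the case of Theorem 6(a) in \cite{BSW} in which the base field is $\F_q(t)$ and the completion at infinity is prescribed. It implies that $3\nmid h_D$ with lower density at least $1/2$.
\item The case $q\equiv1\pmod\ell$, in which the limit is different, is treated by Lipnowski--Sawin--Tsimerman \cite{LST}. The individual moments of the class group for large fixed $q$ were found by Landesman--Levy \cite{LL}; see Ma \cite{Ma2} for error terms. All these results concern the Sylow subgroup, so they bear only on divisibility in Conjecture \ref{conj}.
\end{enumerate}
\end{remark}

For an odd prime $\ell$, put
$$c_\ell=\prod_{i\geq1}(1+\ell^{-i})^{-1}.$$
This is the limit, as $g\to\infty$, of the proportion of elements of $\Sp_{2g}(\F_\ell)$ without eigenvalue $1$. Our main result, proved in \S5, is the following.

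\begin{theorem}\label{main}
\begin{enumerate}
\item[]
\item Let $m>1$ be odd and squarefree, and let $\eta>0$. There is a $q_0=q_0(m,\eta)$ with the following property. If $q\geq q_0$ and $s\in\Z/m$ satisfies $qs^2=1$, then for every choice of signs $(\epsilon_\ell)_{\ell\mid m}$,
$$\limsup_{n\to\infty}\Big|\Prob_n\Big(\leg{P_D(s)}{\ell}=\epsilon_\ell\text{ for all }\ell\mid m\Big)-\prod_{\ell\mid m}\frac{c_\ell}{2}\Big|\leq\eta.$$
\item If $q\equiv1\pmod 6$ and $q\neq7$, then for $a=1$ and for $a=2$,
$$\liminf_{n\to\infty}\,\Prob_n(h_D\equiv a\bmod 3)\geq\frac14.$$
\end{enumerate}
\end{theorem}

Different choices of $s$ give the following consequences.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[]
\item For $a=1,2$, the upper and lower limits of $\Prob_n(h_D\equiv a\bmod 3)$ as $n\to\infty$ both tend to $c_3/2=0.3195\ldots$ as $q\to\infty$ with $q\equiv1\pmod3$.
\item The conclusion of Theorem \ref{main}(1) holds for the class number $h_D$ if $q\equiv1\pmod m$, and for the central value $P_D(q^{-1/2})$ if $q$ is a square prime to $m$.
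\item If $j\geq1$ and $q^{2j+1}\equiv1\pmod m$, it holds for the order of $K_{2j}(\F_q[t,\sqrt D])$, with $n$ restricted to odd values.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (2), take $s=1$ or $s=q^{-1/2}$. For odd $n$, the ring $\F_q[t,\sqrt D]$ has zeta function $P_D(u)/(1-qu)$. By \cite[Theorem 1.10 and Proposition 3.2]{DP}, applied with trivial Galois group, its groups $K_{2j+1}$ and $K_{2j}$ have orders $q^{j+1}-1$ and $P_D(q^j)$. So (3) is the case $s=q^j$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[]
\item To our knowledge, neither of the two classes in Theorem \ref{main}(2) was known to have positive lower density for any $q\equiv1\pmod3$.
\item We do not prove Conjecture \ref{conj} in full. The limits in Theorem \ref{main}(1) are taken in the same order as in Theorem \ref{EVWthm}, so we do not get an exact density for fixed $q$. For $\ell\geq5$ we do not separate two residues with the same Legendre symbol.
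\item The method says nothing about $h_D$ modulo $3$ when $q\equiv2\pmod3$. In that case the functional equation shows that twisting by a non-square constant multiplies $h_D$ by $(-1)^g$ modulo $3$. This interchanges the two classes in odd genus, but even genus remains open. The field $\F_7$ is excluded only because the estimate in \S4 requires $\sqrt q>1+\sqrt3$.
\end{enumerate}
\end{remark}

The Legendre symbol of $\det(1-\gamma)$ is, up to a fixed sign, the character of the Weil representation at a symplectic matrix $\gamma$ without eigenvalue $1$. This representation has dimension only $\ell^g$. That is small enough for the trace formula to give cancellation at fixed $q$, once the cohomology of the braid group is shown to vanish in a linear range. The unwanted contribution of the matrices with eigenvalue $1$ is then removed by a sieve. Homological vanishing has been used to bound other arithmetic sums by Ellenberg--Shusterman \cite{ES} and Ma \cite{Ma1}. Square classes of central values also occur in the work of Abdurrahman--Venkatesh \cite{AV}, who give a formula for them in the complementary case where Frobenius is orthogonal.

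\section{Algebraic Background}

This section collects what we need about Weil representations and the cohomology of braid groups. All representations are complex and finite dimensional.

\subsection{The Weil Representation}
Let $\ell$ be an odd prime and let $V$ be a symplectic space of dimension $2g$ over $\F_\ell$. For a non-trivial character $\psi$ of $\F_\ell$, the Heisenberg representation is an irreducible family of operators $\rho(v)$, $v\in V$, on a space of dimension $\ell^g$, with
$$\rho(v)\rho(w)=\psi(\tfrac12\langle v,w\rangle)\rho(v+w).$$
The Weil representation $\omega=\omega_\psi$ of $\Sp(V)$, normalized as in \cite{Th}, acts on the same space and satisfies $\omega(\gamma)\rho(v)\omega(\gamma)^{-1}=\rho(\gamma v)$. Its dual is $\omega_{\bar\psi}$. Since $\psi$ is arbitrary, everything we prove about $\omega$ applies to its dual as well.

Put $r(\gamma)=\dim\ker(\gamma-1)$, and let $T_v$ be the transvection $x\mapsto x+\langle x,v\rangle v$.

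\begin{proposition}\label{weil}
Let $\gamma\in\Sp(V)$ and $0\neq v\in V$.
\begin{enumerate}
\item We have $(\tr\omega(\gamma))^2=\big(\leg{-1}{\ell}\ell\big)^{r(\gamma)}$.
\item If $r(\gamma)=0$, then $\tr\omega(\gamma)=\leg{(-1)^g\det(1-\gamma)}{\ell}$.
\item On the $\psi(a)$-eigenspace of $\rho(v)$, the operator $\omega(T_v)$ is the scalar $\psi(-a^2/2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) and (2), see Theorem 1A in \cite{Th} and the remarks following it. The operator described in (3) conjugates $\rho(x)$ to $\rho(T_vx)$, so it is a scalar multiple of $\omega(T_v)$. Its trace is $\ell^{g-1}\sum_a\psi(-a^2/2)\neq0$, which equals $\tr\omega(T_v)$ by the same theorem.
\end{proof}

\begin{lemma}\label{noinv}
Let $V'\subseteq V$ be a non-degenerate subspace of dimension $2k+2$, and let $X\subseteq V^k$ be stable under $\Sp(V)$. Then $\omega\otimes\C[X]$ has no non-zero vector fixed by $\Sp(V')$.
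\end{lemma}

\begin{proof}
By Frobenius reciprocity, it is enough to show that the stabilizer in $\Sp(V')$ of any $(x_1,\dots,x_k)\in X$ has no invariants in $\omega$. The vectors of $V'$ orthogonal to all the $x_i$ form a subspace of dimension at least $k+2$, which cannot be totally isotropic. Choose $v,w$ in it with $\langle v,w\rangle\neq0$. The stabilizer contains $T_v$ and $T_w$. By Proposition \ref{weil}(3), a vector fixed by both is fixed by $\rho(v)$ and $\rho(w)$. It is then fixed by their commutator $\psi(\langle v,w\rangle)\neq1$, so it is zero.
\end{proof}

Our sieve uses the following functions of an integer $r\geq0$:
$$a_{\ell,k}(r)=\prod_{i=1}^k\frac{\ell^r-\ell^{i-1}}{\ell^i-1},\qquad \Phi_{\ell,K}(r)=\sum_{k=0}^{K-1}(-1)^ka_{\ell,k}(r).$$
The numerator of $a_{\ell,k}(r(\gamma))$ counts the linearly independent $k$-tuples in $V$ fixed by $\gamma$. In particular, $a_{\ell,k}(r)\geq0$. We also put
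$$\alpha_{\ell,k}=\frac{\ell^{k(k-1)/2}}{\prod_{i=1}^k(\ell^i-1)}=\frac{\ell^{-k}}{\prod_{i=1}^k(1-\ell^{-i})}.$$

\begin{lemma}\label{sieve}
Let $K\geq1$.
\begin{enumerate}
\item We have $\Phi_{\ell,K}(0)=1$, and $\ell^{r/2}|\Phi_{\ell,K}(r)|\leq\ell^{K/2}a_{\ell,K}(r)$ for all $r\geq1$.
\item We have $\alpha_{\ell,k}\leq2\ell^{-k}$ and $\sum_{k\geq0}(-1)^k\alpha_{\ell,k}=c_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Induction on $K$ gives $\Phi_{\ell,K}(r)=\prod_{i=1}^{K-1}(\ell^i-\ell^r)/(\ell^i-1)$. This is $1$ for $r=0$ and $0$ for $1\leq r<K$. For $r\geq K$,
$$|\Phi_{\ell,K}(r)|=\frac{\ell^K-1}{\ell^r-1}\,a_{\ell,K}(r)\leq\ell^{K-r}a_{\ell,K}(r),$$
which proves (1). The inequality in (2) holds because $\prod_i(1-\ell^{-i})\geq1-\sum_i\ell^{-i}\geq1/2$. The equality is Euler's identity
$$\sum_{k\geq0}\frac{z^k}{(1-x)\cdots(1-x^k)}=\prod_{i\geq0}(1-zx^i)^{-1}$$
at $x=1/\ell$ and $z=-1/\ell$.
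\end{proof}

\subsection{Cohomology of Braid Groups}\label{braids}
Let $B_n$ be the braid group, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. For a permutation $w$ of length $l(w)$, let $\sigma_w$ be the positive braid given by a reduced word for $w$.

The cohomology of a $B_n$-module $M$ is computed by the Fox--Neuwirth--Salvetti complex (see \cite{DS,ETW})
$$C^i(M)=\bigoplus_{I\subseteq\{1,\dots,n-1\},\ |I|=i}M.$$
A set $I$ divides the strands into blocks, with $j$ and $j+1$ in the same block exactly when $j\in I$. Adding an element $j\notin I$ merges two adjacent blocks. The corresponding component of the differential is
\begin{equation}\label{diff}
(-1)^{|\{i\in I\,:\,i<j\}|}\sum_w(-1)^{l(w)}\sigma_w,
\end{equation}
where $w$ runs over the shuffles of these two blocks. If only the subsets $I$ of a given set $\Lambda$ are used, one obtains the cohomology of the subgroup generated by the $\sigma_j$ with $j\in\Lambda$. Counting cochains gives
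\begin{equation}\label{trivial}
\sum_i\dim H^i(B_n,M)\leq2^{n-1}\dim M.
\end{equation}

For tensor powers of braided vector spaces, vanishing theorems of the following kind are proved in \cite{ES,Ma1}. We give a direct proof of the version that we need.

\begin{lemma}\label{vanishing}
Let $M$ be a representation of $B_n$ with finite image, and suppose that $M^{B_d}=0$ for some $2\leq d\leq n$. Then $H^i(B_n,M)=0$ for $i<\frac12\lfloor n/d\rfloor$.
\end{lemma}

\begin{proof}
Put $b=\lfloor n/d\rfloor$. The set of cuts $\Sigma=\{d,2d,\dots,(b-1)d\}$ divides the strands into $b$ intervals, each of length at least $d$. Filter $C^\bullet(M)$ by $|I\cap\Sigma|$. The associated graded complex is a direct sum, over $J\subseteq\Sigma$, of complexes $C_J$ consisting of the terms with $I\cap\Sigma=J$. It is enough to prove the vanishing for each $C_J$.

Call an interval isolated if no cut adjacent to it lies in $J$. The number $e$ of isolated intervals is at least $b-2|J|$. Let $\Lambda$ be the set of $j$ such that $j$ and $j+1$ lie in the same isolated interval. The $\sigma_j$ with $j\in\Lambda$ generate a product $G_1\times\dots\times G_e$ of braid groups, each containing a conjugate of $B_d$. As $M$ has finite image, its restriction to this product is a direct sum of external tensor products of irreducible representations. By hypothesis none of the tensor factors is trivial. The K\"unneth formula gives
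$$H^i(G_1\times\dots\times G_e,M)=0\qquad\text{for }i<e.$$

Now filter $C_J$ by $|I\setminus\Lambda|$. In the terms of $C_J$, no block crosses an end of an isolated interval. By \eqref{diff}, the graded piece with a fixed set $I'=I\setminus\Lambda$ is therefore, after changing the signs of some summands, the complex computing $H^\bullet(G_1\times\dots\times G_e,M)$, shifted by $|I'|\geq|J|$. Hence $H^i(C_J)=0$ for $i<|J|+e$. Finally, $|J|+e\geq|J|+e/2\geq b/2$.
\end{proof}

For permutation representations we use homological stability instead.

\begin{theorem}[Ellenberg--Venkatesh--Westerland]\label{betti}
Let $A$ be a finite abelian group of odd order. Let $\sigma_j$ act on $A^n$ by replacing $(a_j,a_{j+1})$ with $(2a_j-a_{j+1},a_j)$. There is a constant $C_A$ such that $\dim H^i(B_n,\C[A^n])\leq C_A^{i+1}$ for all $i$ and $n$.
\end{theorem}

\begin{proof}
This is the Hurwitz action for the class of involutions in $A\rtimes\{\pm1\}$, which satisfies the non-splitting condition of \cite{EVW}. By Theorem 6.1 of loc.\ cit., the $i$-th Betti number is periodic in $n$, with period independent of $i$, once $n$ exceeds a linear function of $i$. Combine this with \eqref{trivial}.
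\end{proof}

\section{Hyperelliptic curves, monodromy and Frobenius traces}

In this section we turn the cohomological statements of \S2 into estimates for averages over $\mc H_n$. Fix an odd squarefree $m>1$ and an $s\in\Z/m$ with $qs^2=1$.

\subsection{Monodromy}\label{monodromy}
Let $\Conf_n$ be the scheme of monic squarefree polynomials of degree $n$ over $\Z[1/2m]$. Its complex points form a $K(B_n,1)$. The groups $H^1(C_D,\Z/m)$ of the geometric fibres form a local system on $\Conf_n$. Let $V=\bigoplus_{\ell\mid m}V_\ell$ be its fibre at a complex base point, so that $\Sp(V)=\prod_{\ell\mid m}\Sp(V_\ell)$.

By the Picard--Lefschetz formula, with a suitable sign for the pairing, $V$ is generated by vanishing cycles $\delta_1,\dots,\delta_{n-1}$ such that
$$\langle\delta_j,\delta_{j+1}\rangle=1,\qquad\langle\delta_i,\delta_j\rangle=0\ \text{ for }|i-j|>1,$$
and $\sigma_j$ acts as $T_{\delta_j}$. For odd $d$ with $3\leq d\leq n$, the cycles $\delta_1,\dots,\delta_{d-1}$ are a basis of a unimodular submodule $V'$. By A'Campo \cite{AC}, the image of $B_d$ in $\Sp_{d-1}(\Z)$ contains the congruence subgroup of level $2$. As $m$ is odd, $B_d$ maps onto $\Sp(V')$. The case $d=2g+1$ shows that $B_n$ maps onto $\Sp(V)$.

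\begin{lemma}\label{perm}
If $X\subseteq V^k$ is stable under $\Sp(V)$, then $\dim H^i(B_n,\C[X])\leq C^{i+1}$, where $C$ depends only on $m$ and $k$.
\end{lemma}

\begin{proof}
Let $B_n$ act on $(\Z/m)^n$ as in Theorem \ref{betti}, and put $v_j=e_j+e_{j+1}$, where the $e_j$ are the standard basis vectors. Then $\sigma_j(a)=a+(a_j-a_{j+1})v_j$. So the $v_j$ are a basis of a stable submodule, and $v_j\mapsto\delta_j$ is an equivariant surjection from this submodule onto $V$. Consequently $\C[X]$ is a subquotient of $\C[A^n]$ for $A=(\Z/m)^k$. The action has finite image, so $\C[X]$ is a direct summand, and Theorem \ref{betti} applies.
\end{proof}

\subsection{Averages of Frobenius traces}
Embed the Witt ring $W(\overline\F_q)$ in $\C$, and use it to identify $V$ with a geometric fibre in characteristic $p$. The geometric Frobenius $F_D$ at $D\in\mc H_n$ multiplies the pairing by $q$. Twist the local system over $\F_q$ by the character of $\mathrm{Gal}(\overline\F_q/\F_q)$ sending geometric Frobenius to $s$. Since $qs^2=1$, we obtain a homomorphism
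$$\pi_1(\Conf_{n,\F_q})\longrightarrow\Sp(V).$$
Its Frobenius class at $D$ is $\gamma_D=sF_D$, and
\begin{equation}\label{det}
\det(1-\gamma_D)=P_D(s)\quad\text{in }\Z/m.
\end{equation}

\begin{proposition}\label{trace}
For every representation $M$ of $\Sp(V)$,
$$\Big|(1-q^{-1})\,\E_n\tr(\gamma_D\mid M)-\dim M^{\Sp(V)}\Big|\leq\sum_{i\geq1}q^{-i/2}\dim H^i(B_n,M^*).$$
\end{proposition}

\begin{proof}
Choose a prime $\lambda\nmid q$ and an isomorphism $\overline\Q_\lambda\simeq\C$. Then $M$ defines a lisse sheaf $\mc M$ on $\Conf_{n,\F_q}$ with finite monodromy, hence of weight $0$. We have $|\mc H_n|=q^n(1-q^{-1})$, and the trace formula reads
$$\sum_{D\in\mc H_n}\tr(\gamma_D\mid M)=\sum_{i\geq0}(-1)^i\tr\big(\mathrm{Frob}\mid H_c^{2n-i}(\Conf_{n,\overline\F_q},\mc M)\big).$$

Over $W(\overline\F_q)$, consider the finite \'etale $\Sp(V)\times S_n$-cover of $\Conf_n$ given by a symplectic trivialization of the local system and an ordering of the roots. It is also a finite \'etale cover of the ordered configuration space, which is the complement of a relative normal crossings divisor in a smooth proper scheme. So its geometric special and generic fibres have equivariantly isomorphic cohomology (see Lemma 7.6 and Proposition 7.7 in \cite{EVW}). Taking isotypic parts and using Poincar\'e duality, we get
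$$\dim H_c^{2n-i}(\Conf_{n,\overline\F_q},\mc M)=\dim H^i(B_n,M^*).$$
The case $i=0$, for all $M$, shows that the geometric monodromy group is still $\Sp(V)$. Hence the term $i=0$ of the trace formula is $q^n\dim M^{\Sp(V)}$. By Deligne's theorem, the eigenvalues in the $i$-th term have absolute value at most $q^{n-i/2}$.
\end{proof}

Let $\omega_\ell$ be a Weil representation of $\Sp(V_\ell)$, regarded as a representation of $\Sp(V)$. Put $r_\ell(D)=\dim\ker(\gamma_D-1\mid V_\ell)$.

\begin{proposition}\label{moments}
Let $K\geq1$. There are constants $q_1$ and $C_1$, depending only on $m$ and $K$, such that the following hold whenever $q\geq q_1$ and $0\leq k_\ell\leq K$ for all $\ell\mid m$.
\begin{enumerate}
\item For $n\geq2K+3$,
$$\Big|\E_n\prod_{\ell\mid m}a_{\ell,k_\ell}(r_\ell(D))-\prod_{\ell\mid m}\alpha_{\ell,k_\ell}\Big|\leq C_1q^{-1/2}.$$
\item For every divisor $m'>1$ of $m$,
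$$\lim_{n\to\infty}\E_n\prod_{\ell\mid m}a_{\ell,k_\ell}(r_\ell(D))\prod_{\ell\mid m'}\tr\omega_\ell(\gamma_D)=0.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Put $d=2K+3$ and let $n\geq d$. Let $X_\ell$ be the set of linearly independent $k_\ell$-tuples in $V_\ell$. Adding zero entries, we view $X=\prod_\ell X_\ell$ as a subset of $V^K$. The product in (1) is
$$\tr(\gamma_D\mid\C[X])\Big/\prod_{\ell\mid m}\prod_{i=1}^{k_\ell}(\ell^i-1).$$

By Witt's theorem, the $\Sp(V_\ell)$-orbit of an element of $X_\ell$ is determined by its Gram matrix. Every alternating matrix occurs, because $g\geq k_\ell$. So $X$ has $\prod_\ell\ell^{k_\ell(k_\ell-1)/2}$ orbits. By Lemma \ref{perm}, the error in Proposition \ref{trace} for $\C[X]$ is at most $\sum_{i\geq1}C^{i+1}q^{-i/2}$. This is at most $2C^2q^{-1/2}$ if $q\geq4C^2$, and (1) follows.

For (2), take $M=\C[X]\otimes\bigotimes_{\ell\mid m'}\omega_\ell$ and choose a prime $\ell\mid m'$. By \S\ref{monodromy}, the image of $B_d$ in $\Sp(V)$ contains $\Sp(V'_\ell)$, where $V'_\ell\subseteq V_\ell$ is non-degenerate of dimension $2K+2$. This group acts trivially on the tensor factors belonging to the other primes. Lemma \ref{noinv} therefore shows that neither $M$ nor $M^*$ has $B_d$-invariants. Also, $\dim M\leq m^{2gK+g}\leq m^{(K+1/2)n}$. Lemma \ref{vanishing}, \eqref{trivial} and Proposition \ref{trace} now give
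$$|\E_n\tr(\gamma_D\mid M)|\leq\big(2m^{K+1/2}\big)^n\,q^{-\lfloor n/d\rfloor/4}.$$
This tends to $0$ if $q>(2m^{K+1/2})^{4d}$.
\end{proof}

\section{The Gaussian Shuffle Algebra}

The bound \eqref{trivial} is too weak for small $q$. In this section $m=\ell=3$, and we prove the following sharper estimate.

\begin{proposition}\label{small}
For $q\geq13$ we have $\sum_{i\geq0}q^{-i/2}\dim H^i(B_n,\omega)=O\big((5/6)^n\big)$.
\end{proposition}

We first embed $\omega$ in a tensor power of the Gaussian braided vector space (see \cite{GJ,GR}). We then bound the homology of its shuffle algebra in terms of that of its Nichols subalgebra, a strategy due to Ellenberg--Tran--Westerland \cite{ETW}.

\subsection{The Gaussian braiding}
Let $\zeta=\psi(1)$, a primitive cube root of unity. Let $U$ have orthonormal basis $(e_a)_{a\in\Z/3}$, and define a unitary operator on $U\otimes U$ by
$$\theta(e_a\otimes e_b)=\zeta^ae_a\otimes e_{b+1}.$$
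Put $p=(1+\theta+\theta^2)/3$ and $R=p+\zeta(1-p)$. A subscript $j$ indicates the action on the factors $j$ and $j+1$ of $U^{\otimes n}$. We have
\begin{equation}\label{rel}
\theta_j^3=1,\qquad\theta_{j+1}\theta_j=\zeta\theta_j\theta_{j+1},\qquad\theta_i\theta_j=\theta_j\theta_i\ \text{ for }|i-j|>1.
\end{equation}
Hence the $p_j$ are orthogonal projections with $p_jp_{j\pm1}p_j=p_j/3$, and
$$R_1R_2R_1-R_2R_1R_2=(1-\zeta)\big(\zeta+(1-\zeta)^2/3\big)(p_1-p_2)=0.$$
So $\sigma_j\mapsto R_j$ is a representation of $B_n$ on $U^{\otimes n}$.

\begin{lemma}\label{embed}
For all $i$, we have $\dim H^i(B_n,\omega)\leq3^{-n/2}\dim H^i(B_n,U^{\otimes n})$.
\end{lemma}

\begin{proof}
The relations \eqref{rel} define a twisted group algebra of $(\Z/3)^{n-1}$, which is semisimple. Every non-trivial monomial in the $\theta_j$ has trace zero on $U^{\otimes n}$, so $U^{\otimes n}$ is a sum of three copies of the regular representation. The operators $\rho((-1)^j\delta_j)$ also satisfy \eqref{rel}. As the $\delta_j$ span $V$, they define an irreducible module of dimension $3^g$. By Proposition \ref{weil}(3), $R_j$ acts on this module as $\omega(T_{\delta_j})$. Thus $U^{\otimes n}$ has $3^{g+1}\geq3^{n/2}$ copies of $\omega$ as a direct summand.
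\end{proof}

\subsection{The shuffle algebra and its Nichols subalgebra}
Let $\mc A=\bigoplus_{n\geq0}U^{\otimes n}$, with the product
$$a\cdot b=\sum_w(-1)^{l(w)}\sigma_w(a\otimes b)$$
for homogeneous $a$ and $b$, where $w$ runs over the shuffles. This is the quantum shuffle algebra of the braiding $-R$. The deconcatenation coproduct $\Delta:\mc A\to\mc A\otimes\mc A$ is an algebra homomorphism for the braided product on $\mc A\otimes\mc A$ (see \cite{Ro} or \cite[\S2]{ETW}). By \eqref{diff}, the complex $C^\bullet(U^{\otimes n})$ is, after changing the signs of some summands, the degree $n$ part of the bar complex of $\mc A$. As in Theorem 1.3 of \cite{ETW}, this gives
\begin{equation}\label{tor}
H^i(B_n,U^{\otimes n})\simeq\Tor^{\mc A}_{n-i}(\C,\C)_n.
\end{equation}

Let $\mc B\subseteq\mc A$ be the subalgebra generated by $U$. We write $H_M(z)$ for the Hilbert series of a graded vector space $M$. For a graded left $\mc A$-module $M$ we put
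$$P^{\mc A}_M(x,z)=\sum_{j,n}\dim\Tor_j^{\mc A}(\C,M)_n\,x^jz^n,$$
and similarly for $\mc B$. The symbol $\preceq$ denotes coefficientwise inequality.

\begin{lemma}\label{nichols}
We have $H_{\mc B}(z)=1+3z+6z^2+9z^3+9z^4$ and
$$P^{\mc B}_{\C}(x,z)\preceq\frac{1+3xz+3x^2z^2}{1-27x^3z^6}.$$
\end{lemma}

\begin{proof}
Let $Z_n\subseteq U^{\otimes n}$ be the common kernel of the $p_j$. It is the orthogonal complement of the sum of their images. The normalized trace $\tau$ satisfies $\tau(fp_j)=\tau(f)/3$ for $f$ in the algebra generated by $\theta_1,\dots,\theta_{j-1}$, because non-trivial monomials have trace zero. So the Jones--Wenzl recursion \cite{Jo,We} applies to the projections onto the $Z_n$. It says that their traces $\tau_n=3^{-n}\dim Z_n$ satisfy
$$\tau_0=\tau_1=1,\qquad\tau_{n+1}=\tau_n-\tau_{n-1}/3,$$
as long as $\tau_1,\dots,\tau_n$ are non-zero. We find $\dim Z_n=6,9,9,0$ for $n=2,3,4,5$. It follows that $Z_n=0$ for all $n\geq5$.

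The multiplication map $U^{\otimes n}\to\mc B_n$ is $\sum_{w\in S_n}(-1)^{l(w)}\sigma_w$. It has $1-R_j$ as a right factor, so it kills the image of each $p_j$. On $Z_n$ it is the scalar $\prod_{j=1}^n(1+v+\dots+v^{j-1})$ with $v=-\zeta$. Since $v$ has order $6$, this scalar is non-zero for $n\leq5$. Hence $\mc B_n\simeq Z_n$, and $\mc B$ is the quotient of the tensor algebra of $U$ by the ideal generated by the three dimensional space $\mathrm{im}(p)$.

This presentation gives an exact sequence of graded left $\mc B$-modules
$$0\to L\to\mc B\otimes\mathrm{im}(p)\to\mc B\otimes U\to\mc B\to\C\to0,$$
in which
\begin{equation}\label{hilb}
H_L(z)=(1-3z+3z^2)H_{\mc B}(z)-1=27z^6.
\end{equation}
Being concentrated in a single degree, $L$ is a sum of $27$ shifted copies of the trivial module. Splicing copies of the sequence gives a free resolution of $\C$, whose generators are counted by the stated series.
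\end{proof}

The next lemma is the argument of Milnor and Moore \cite{MM} in our setting.

\begin{lemma}\label{free}
The algebra $\mc A$ is a free graded right $\mc B$-module.
\end{lemma}

\begin{proof}
Let $\pi:\mc A\to\mc A/\mc AU$ be the projection. Choose homogeneous $a_i\in\mc A$ whose images form a basis. By induction on the degree, they generate $\mc A$ as a right $\mc B$-module.

For $b\in U$ we have $\Delta(b)=b\otimes1+1\otimes b$, and $\Delta(a)(b\otimes1)\in\mc AU\otimes\mc A$ for all $a\in\mc A$. Hence $(\pi\otimes1)\Delta$ commutes with right multiplication by $b$, acting on the second factor of the target. It is therefore right $\mc B$-linear. Suppose that $\sum a_ib_i=0$ with $b_i\in\mc B$ not all zero, and let $e$ be the largest degree of an $a_i$ with $b_i\neq0$. Apply $(\pi\otimes1)\Delta$ and take the component whose first factor has degree $e$. This gives $\sum_{\deg a_i=e}\pi(a_i)\otimes b_i=0$, a contradiction.
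\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
By Lemma \ref{free}, we have $H_{\mc A}=(1+N)H_{\mc B}$ for a power series $N(z)$ with non-negative coefficients and no constant term. By \eqref{hilb},
$$1+N(z)=\frac{1-3z+3z^2}{(1-3z)(1+27z^6)},\qquad\text{so}\quad N(z)\leq\frac{3z^2}{1-3z}\quad\text{for }0\leq z<\tfrac13.$$

Let $M$ be a non-negatively graded left $\mc A$-module with finite dimensional components. Define $M'$ by the exact sequence
$$0\to M'\to\mc A\otimes_{\mc B}M\to M\to0.$$
Lemma \ref{free} gives $H_{M'}=NH_M$ and $\Tor^{\mc A}(\C,\mc A\otimes_{\mc B}M)\simeq\Tor^{\mc B}(\C,M)$. Filtering $M$ by degree gives $P^{\mc B}_M\preceq P^{\mc B}_{\C}H_M$. The long exact sequence of $\Tor$ now shows that
$$P^{\mc A}_M\preceq P^{\mc B}_{\C}H_M+xP^{\mc A}_{M'}.$$
Iterating this, starting from $M=\C$, we obtain
\begin{equation}\label{poincare}
P^{\mc A}_{\C}(x,z)\preceq\frac{P^{\mc B}_{\C}(x,z)}{1-xN(z)}.
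\end{equation}

Put $y=6/5$, $x=\sqrt q$ and $z=y/\sqrt{3q}$. For $q\geq13$ we have $z<1/3$ and $27x^3z^6=y^6q^{-3/2}<1$. Moreover,
$$xN(z)\leq\frac{y^2}{\sqrt q-\sqrt3\,y}\leq\frac{1.44}{1.52}<1.$$
By Lemma \ref{nichols} and \eqref{poincare}, the series $P^{\mc A}_{\C}$ converges at $(x,z)$. By \eqref{tor}, its value is
$$\sum_ny^n\,3^{-n/2}\sum_iq^{-i/2}\dim H^i(B_n,U^{\otimes n}).$$
The terms of this series are bounded, and Lemma \ref{embed} gives the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Part (1), square classes modulo $m$}
Fix $K\geq1$. For $\ell\mid m$, let $f_\ell$ be the indicator function on $\mc H_n$ of the condition $\leg{P_D(s)}{\ell}=\epsilon_\ell$. Define
\begin{align*}
\widetilde f_\ell(D)&=\frac12\,\Phi_{\ell,K}(r_\ell(D))\Big(1+\epsilon_\ell\leg{-1}{\ell}^{g}\tr\omega_\ell(\gamma_D)\Big),\\
e_\ell(D)&=\ell^{K/2}a_{\ell,K}(r_\ell(D)).
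\end{align*}
If $r_\ell(D)=0$, then $\widetilde f_\ell(D)=f_\ell(D)$ by \eqref{det} and Proposition \ref{weil}(2). If $r_\ell(D)\geq1$, then $f_\ell(D)=0$, while $|\widetilde f_\ell(D)|\leq e_\ell(D)$ by Proposition \ref{weil}(1) and Lemma \ref{sieve}(1). So $|f_\ell-\widetilde f_\ell|\leq e_\ell$ everywhere. Since $|f_\ell|\leq1$, it follows that
\begin{equation}\label{approx}
\Big|\prod_{\ell\mid m}f_\ell-\prod_{\ell\mid m}\widetilde f_\ell\Big|\leq\prod_{\ell\mid m}(1+e_\ell)-1.
\end{equation}

Expand $\prod_\ell\widetilde f_\ell$ and $\prod_\ell(1+e_\ell)$. Each is a linear combination of the functions in Proposition \ref{moments}, and the number and size of the coefficients are bounded in terms of $m$ and $K$. For $q\geq q_1$, the terms which contain a Weil character have average tending to $0$. The others are evaluated by Proposition \ref{moments}(1). Averaging \eqref{approx} and using $\ell^{K/2}\alpha_{\ell,K}\leq2\ell^{-K/2}$, we obtain
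\begin{multline*}
\limsup_{n\to\infty}\Big|\E_n\prod_{\ell\mid m}f_\ell-\prod_{\ell\mid m}\frac12\sum_{k=0}^{K-1}(-1)^k\alpha_{\ell,k}\Big|\\
\leq\prod_{\ell\mid m}(1+2\ell^{-K/2})-1+C_2q^{-1/2},
\end{multline*}
where $C_2$ depends only on $m$ and $K$.

By Lemma \ref{sieve}(2), we can choose $K=K(m,\eta)$ so that the second product on the left is within $\eta/3$ of $\prod_\ell(c_\ell/2)$, and so that $\prod_\ell(1+2\ell^{-K/2})-1\leq\eta/3$. Then any $q_0\geq q_1$ with $C_2q_0^{-1/2}\leq\eta/3$ has the required property. \hfill$\square$

\subsection{Part (2), residues modulo $3$}
Now $m=3$, $s=1$ and $q\geq13$. Write $r=r_3(D)$ and $w_D=(-1)^g\tr\omega_3(\gamma_D)$. Since $V$ is dual to the $3$-torsion of the Jacobian, we have $3^r=|\mathrm{Pic}^0(C_D)[3]|$. By Proposition \ref{weil} and \eqref{det}:
\begin{itemize}
\item if $r=0$, then $w_D=\leg{h_D}{3}$;
\item if $r$ is odd, then $w_D$ is purely imaginary;
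\item if $r$ is even, then $w_D=\pm3^{r/2}$.
\end{itemize}
Let $\epsilon=\pm1$ and let $f$ be the indicator function of the condition $h_D\equiv\epsilon\pmod3$. We claim that
\begin{equation}\label{minorant}
f(D)\geq\frac{3-3^r}{4}+\frac\epsilon2\,\mathrm{Re}(w_D).
\end{equation}
For $r=0$ this is an equality. For odd $r$ the right side is $(3-3^r)/4\leq0$. For even $r\geq2$ it is at most $(3-3^{r/2})(1+3^{r/2})/4\leq0$. This proves the claim.

By Lemma \ref{noinv} with $k=0$, the representation $\omega_3$ has no $\Sp(V)$-invariants. Proposition \ref{trace}, together with Proposition \ref{small} for the dual of $\omega_3$, therefore gives
$$\E_n\,w_D=O\big((5/6)^n\big).$$
By Theorem \ref{DW}, the average of $3^r$ tends to $2$. Averaging \eqref{minorant}, we conclude that
$$\liminf_{n\to\infty}\Prob_n(h_D\equiv\epsilon\bmod3)\geq\frac{3-2}{4}=\frac14.$$
Both parts of Theorem \ref{main} are now established. \hfill$\square$

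\begin{thebibliography}{99}

\bibitem{AV} A. Abdurrahman and A. Venkatesh, \emph{Symplectic Reidemeister torsion and symplectic $L$-functions}, Invent. Math. (2025).

\bibitem{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979), 318--327.

\bibitem{Ach} J. Achter, \emph{The distribution of class groups of function fields}, J. Pure Appl. Algebra 204 (2006), 316--333.

\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

\bibitem{CFHS} W. Castryck, A. Folsom, H. Hubrechts and A. Sutherland, \emph{The probability that the number of points on the Jacobian of a genus $2$ curve is prime}, Proc. London Math. Soc. 104 (2012), 1235--1270.

\bibitem{DW} B. Datskovsky and D. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988), 116--138.

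\bibitem{DS} C. De Concini and M. Salvetti, \emph{Cohomology of Artin groups}, Math. Res. Lett. 3 (1996), 293--297.

\bibitem{DP} J. Dodge and C. D. Popescu, \emph{The refined Coates--Sinnott conjecture for characteristic $p$ global fields}, J. Number Theory 133 (2013). Numbering as in the arXiv version.

\bibitem{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

\bibitem{ETW} J. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016), 729--786.

\bibitem{FW} E. Friedman and L. Washington, \emph{On the distribution of divisor class groups of curves over a finite field}, in Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989, 227--239.

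\bibitem{GR} C. Galindo and E. Rowell, \emph{Braid representations from unitary braided vector spaces}, J. Math. Phys. 55 (2014), 061702.

\bibitem{GJ} D. Goldschmidt and V. Jones, \emph{Metaplectic link invariants}, Geom. Dedicata 31 (1989), 165--191.

\bibitem{Jo} V. Jones, \emph{Index for subfactors}, Invent. Math. 72 (1983), 1--25.

\bibitem{LL} A. Landesman and I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, arXiv:2410.22210.

\bibitem{LST} M. Lipnowski, W. Sawin and J. Tsimerman, \emph{Cohen--Lenstra heuristics and bilinear pairings in the presence of roots of unity}, arXiv:2007.12533.

\bibitem{Ma1} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.

\bibitem{Ma2} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.

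\bibitem{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem{Ro} M. Rosso, \emph{Quantum groups and quantum shuffles}, Invent. Math. 133 (1998), 399--416.

\bibitem{Th} T. Thomas, \emph{The character of the Weil representation}, J. London Math. Soc. 77 (2008), 221--239.

\bibitem{We} H. Wenzl, \emph{On sequences of projections}, C. R. Math. Rep. Acad. Sci. Canada 9 (1987), 5--9.

\end{thebibliography}

\end{document}
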